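\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\Aff}{\mathbb A}
\newcommand{\MM}{\mathbb M}
\newcommand{\VV}{\mathbb V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\bcov}{{\scriptscriptstyle\mathrm{BCOV}}}
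\newcommand{\GRR}{\mathbf{GRR}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\coker}{coker}

\begin{document}
\title{On the constant in genus one mirror symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eriksson, Freixas i Montplet and Mourougane proved the BCOV conjecture at genus one for Calabi--Yau hypersurfaces in projective space, up to a multiplicative constant. We determine this constant. In the trivializations given by the integral limiting Hodge structure it is trivial, and we prove the resulting exact identity for all Calabi--Yau complete intersections in projective space. We also compute the constant for toric mirror families. It is trivial for ample nef partitions, but not in general: for every Batyrev threefold it is a fixed power of the order of the torsion in $H^2\oplus H^3$. The proof combines the arithmetic Riemann--Roch theorem over $\ZZ$ with an integral comparison of logarithmic Hodge cohomology and nearby cycles. As an application, we obtain an exact Chowla--Selberg formula for the BCOV invariant at the Fermat point, in every dimension.
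\end{abstract}

\subjclass[2020]{Primary: 14J32, 14J33, 58J52. Secondary: 14G40, 14M25.}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Bershadsky--Cecotti--Ooguri--Vafa \cite{BCOV} predicted that the genus one Gromov--Witten invariants of a Calabi--Yau manifold can be read from the analytic torsion of its mirror. This was proved for the quintic by Fang--Lu--Yoshikawa \cite{FLY}, for hypersurfaces of any dimension by Eriksson--Freixas i Montplet--Mourougane \cite{EFM22}, and for the intersection of two cubics by Eriksson--Pochekai \cite{EP}. The Gromov--Witten side of these results is due to Zinger \cite{Zin} and Popa \cite{Pop}. Each of the three theorems holds up to an unknown constant. In this article we compute it.

\subsection{The refined BCOV conjecture and its constant}\label{ss:conj}
Let $f\colon\cZ\to U$ be a smooth projective family of Calabi--Yau manifolds over an open subset of $\Aff^1_\QQ$. The fibers $Z_t$ are connected with trivial canonical bundle. We write $d$ for their dimension and $\chi$ for their Euler characteristic. With $\lambda$ the determinant of cohomology, put
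$\lambda_\bcov=\bigotimes_p\lambda(\Omega^p_{\cZ/U})^{(-1)^pp}$.
By \cite[Prop.~6.1]{EFM22}, for some $\kappa\geq1$ there is an isomorphism over $\QQ$
\[
\GRR\colon\lambda_\bcov^{12\kappa}\overset\sim\longrightarrow(f_*K_{\cZ/U})^{\chi\kappa}
\]
which takes the Quillen-BCOV metric to the $L^2$ metric. For given $\kappa$ it is unique up to sign.

Suppose that the family is \emph{strongly unipotent} at $t=0$: the monodromy is unipotent and the limiting mixed Hodge structure is Hodge--Tate, in all degrees. Near $0$, the bundle $R^qf_*\Omega^p$ is then canonically isomorphic to the constant bundle with fiber $\Gr^W_{2p}H^{p+q}$, see \cite{Del} and \cite[\S6.2]{EFM22}. Its constant sections are called \emph{distinguished}. Let $\eta_{p,q}$ be the distinguished trivialization of $\det R^qf_*\Omega^p$ given by a basis of the lattice
\[
\Gr^W_{2p}\bigl(H^{p+q}(Z_t,\ZZ(p))/\mathrm{torsion}\bigr),\qquad \ZZ(p)=(2\pi i)^p\ZZ .
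\]
Apart from the Tate twist, which only contributes a power of $2\pi i$, these are the integral trivializations of \cite[Rmk.~6.8]{EFM22}. Put $\eta_\bcov=\bigotimes\eta_{p,q}^{(-1)^{p+q}p}$ and define a function $g$ by
\begin{equation}\label{eq:g}
\GRR(\eta_\bcov^{12\kappa})=g(t)\,\eta_{d,0}^{\chi\kappa}.
\end{equation}
If the family is mirror to $X$, then \cite[Conj.~2]{EFM22} predicts that
\begin{equation}\label{eq:conj}
g=C\exp\bigl((-1)^dF_1^A\bigr)^{24\kappa},\qquad
F_1^A(q)=-\frac1{24}\int_Xc_{d-1}(X)\log q+\sum_{\beta>0}\mathrm{GW}_1(X,\beta)\,q^\beta .
\end{equation}
Here $\log q\in H^2(X,\CC)$ is the mirror map and $C$ is an unspecified constant. The version of the conjecture in the introduction of \cite{EFM22} asks for natural trivializations in which no constant appears.

\subsection{Main results}
We first remove the constant from both parts of the main theorem of \cite{EFM22}. We do so for all complete intersections in projective space.

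\begin{maintheorem}
Let $X\subset\PP^n$ be a smooth Calabi--Yau complete intersection of dimension $d\geq3$, with mirror family $Z_z$ and mirror map $q=q(z)$. Near $z=0$:
\begin{enumerate}
\item the refined BCOV conjecture holds exactly, that is,
\[
g(z)=\pm\exp\bigl((-1)^dF_1^A(q)\bigr)^{24\kappa};
\]
\item the BCOV invariant is
\[
\tau_\bcov(Z_z)=\Bigl|\exp\bigl((-1)^dF_1^A(q)\bigr)\Bigr|^4
\left(\frac{\|\eta_{d,0}\|_{L^2}^{\chi/12}}{\|\eta_\bcov\|_{L^2,\bcov}}\right)^2 .
\]
\end{enumerate}
\end{maintheorem}

The sign in (1) is the ambiguity of $\GRR$ itself. Corollary \ref{cor:explicit} rewrites (2) with explicit differential forms. For the quintic, it shows that the constant of \cite[Thm.~5.9]{EFM22}, known there up to a rational factor, is $5^{134}(2\pi)^{-1010}$.

It is natural to ask whether $C=\pm1$ for every mirror pair. The answer is no. Let $X$ be the complete intersection given by a nef partition $-K_P=L_1+\dots+L_r$ of a projective toric variety $P$. We consider two cases, made precise in \S\ref{ss:setting}:
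\begin{enumerate}
\item[(I)] $P$ is smooth, and the Batyrev--Borisov mirror is resolved to a Calabi--Yau manifold by a toric modification;
\item[(II)] $X$ is a Batyrev threefold, attached to any four-dimensional reflexive polytope.
\end{enumerate}
An ample toric divisor $D_w$ on $P$ defines a one-parameter subfamily $Z_t$ of the mirror. Along it, the toric mirror map has the form $q^\beta=\pm t^{D_w\cdot\beta}(1+O(t))$. So, up to sign, the only possible value of $C$ in \eqref{eq:conj} is the leading coefficient of $g$.

\begin{theoremA}
In cases \textup{(I)} and \textup{(II)}, the family $Z_t$ is strongly unipotent and
\[
g(t)=C\,t^{\kappa a}(1+O(t)),\qquad a=(-1)^{d+1}\int_Xc_{d-1}(X)\,D_w .
\]
The constant $C$ is as follows.
\begin{enumerate}
\item In both cases it becomes $\pm1$ when $\eta_\bcov$ and $\eta_{d,0}$ are replaced by their rational multiples $\xi_\bcov$ and $\xi_K$ of Definition \ref{def:cell}.
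\item In case \textup{(I)}, if the $L_i$ are ample, then $C=\pm1$.
\item In case \textup{(II)},
\[
C=\pm\bigl(|\Tors H^2(Z_t,\ZZ)|\cdot|\Tors H^3(Z_t,\ZZ)|\bigr)^{-12\kappa}.
\]
\end{enumerate}
\end{theoremA}

The section $\xi_\bcov$ comes from bases of integral cochain complexes, rather than of their cohomology. Thus $C$ is a kind of Reidemeister torsion. By the computations of Batyrev--Kreuzer \cite{BK}, which also enter the proof of (3), we have $C\neq\pm1$ for exactly $32$ of the $473\,800\,776$ polytopes. For example, if $X$ is the free quotient of a quintic by $\ZZ/5$, the mirror family has one parameter and $C=\pm5^{-12\kappa}$.

Theorem A concerns only the leading term of $g$. Outside the setting of the Main Theorem, we do not prove that the remaining terms are those predicted by \eqref{eq:conj}.

\subsection{Overview of the proof}
\subsubsection*{Arithmetic Riemann--Roch over the integers}
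In \cite{EFM22} the theorem of Gillet--Soul\'e is applied over $\QQ$, and this leaves a rational factor undetermined. We apply it over a ring $\ZZ[t,1/(t\delta)]$ with $\delta(0)=1$, whose units have leading coefficient $\pm1$. The problem becomes the comparison of two lattices in the limit: that of coherent cohomology over $\ZZ$, and that of singular cohomology.

\subsubsection*{Comparison of lattices}
In Section \ref{sec:linear} we show that both are computed by the same complexes of free abelian groups, provided the central fiber is built from pairs of pants and tori. Rational statements of this kind are due to Itenberg--Katzarkov--Mikhalkin--Zharkov \cite{IKMZ} and, for toric degenerations, to Gross--Siebert \cite{GrS}. Section \ref{sec:toric} constructs such models of the mirror families. It also evaluates the exponent $a$, whose value is predicted in \cite[\S1.4]{EFM21}, by an $\ell$-adic integral. For $K3$ surfaces such integrals were studied in \cite{SV}.

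\subsubsection*{Torsion}
Section \ref{sec:torsion} computes the torsion in the cohomology of these complexes. In the ample case we use an integral form of Batyrev's Jacobian ring \cite{Bat93}, together with a duality argument borrowed from Arnal--Renaudineau--Shaw \cite{ARS}. For hypersurfaces, the parallel statement in tropical homology follows from \cite{ARS} and the mirror theorem of Matessi--Renaudineau \cite{MR}.

\subsubsection*{Complete intersections}
In Section \ref{sec:ci} we deduce the Main Theorem from Theorem A, by studying the conifold point along the lines of \cite{EFM22}.

\subsection{Application to a Chowla--Selberg formula}
When $n+1$ is prime, \cite[Thm.~7.2]{EFM22} evaluates the BCOV invariant at the Fermat point of the mirror of a hypersurface, modulo algebraic numbers. Theorem \ref{thm:CS} gives the exact value for all $n$. For the mirror quintic it reads
\[
\tau_\bcov=\frac1{5^{21}(2\pi)^{1010}}
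\left(\frac{\Gamma(1/5)}{\Gamma(4/5)}\right)^{295/3}\left(\frac{\Gamma(2/5)}{\Gamma(3/5)}\right)^{5}.
\]
Exact values for bielliptic surfaces were recently obtained in \cite{AE}, from the explicit spectrum.

\section{Linear degenerations and the arithmetic Riemann--Roch theorem}\label{sec:linear}

In this section we single out a class of degenerations over $\ZZ$, and we compute the leading term of $\GRR$ for them. Toric geometry plays no role yet.

\subsection{Metrics and the Riemann--Roch isomorphism}
We follow the normalizations of \cite[\S2]{EFM22}. In particular, the $L^2$ product of harmonic forms is $(2\pi)^{-d}\int\alpha\wedge*\bar\beta$. If $\mathrm{vol}_k$ denotes its Gram determinant on $H^k(Z,\ZZ)/\mathrm{torsion}$, then
\begin{equation}\label{eq:metrics}
h_{L^2,\bcov}=h_{L^2}\prod_k\mathrm{vol}_k^{(-1)^{k+1}k/2},\qquad
\tau_\bcov=h_{Q,\bcov}/h_{L^2,\bcov}.
\end{equation}
Since $\GRR$ is an isometry, \eqref{eq:g} gives
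\begin{equation}\label{eq:taug}
\tau_\bcov=|g|^{1/(6\kappa)}\,\|\eta_{d,0}\|_{L^2}^{\chi/6}\,\|\eta_\bcov\|_{L^2,\bcov}^{-2}.
\end{equation}
We need the following case of \cite[Thm.~2.3, Prop.~6.1]{EFM22}. Over $\ZZ$, the line bundle $\lambda(\Omega^p)$ is the determinant of the perfect complex $Rf_*\Omega^p$.

\begin{theorem}\label{thm:ARR}
Let $R$ be $\ZZ$ or $\QQ$, and let $U\subset\Aff^1_R$ be an open subset that maps onto $\Spec R$. For a smooth projective family of Calabi--Yau varieties over $U$, there are $\kappa\geq1$ and an isometric isomorphism $\GRR$ over $U$. If $(\kappa',\GRR')$ is another such pair, then $\GRR^{\kappa'}=\pm\GRR'^{\,\kappa}$.
\end{theorem}

\subsection{Linear degenerations}
Let $\delta\in\ZZ[t]$ satisfy $\delta(0)=1$. Put $B=\Spec\ZZ[t,1/\delta]$ and $B^\times=B\setminus\{t=0\}$. Let $f\colon\cZ\to B$ be projective of relative dimension $d$, and smooth with geometrically connected fibers over $B^\times$. We assume that $\cZ$ is smooth over $\ZZ$, and that $\cZ_0=\sum D_j$ is a reduced simple normal crossings divisor relative to $\ZZ$. Let $D_J^\circ$ be the locus lying on exactly the $D_j$ with $j\in J$, and put
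\[
\Omega_0^p=\Omega^p_{\cZ/B}(\log\cZ_0)|_{\cZ_0}.
\]

A \emph{stratification} is a finite partition of $\cZ_0$ into locally closed subschemes $S$, each contained in some $D_J^\circ$. We require that the closure $\bar S$ be smooth over $\ZZ$ with geometrically connected fibers, and that $\partial S=\bar S\setminus S$ be a relative simple normal crossings divisor and a union of strata. Dimensions are relative to $\ZZ$. The data also include equations $x_j$ of the $D_j$, $j\in J$, on a neighborhood of $S$, with $\prod x_j=t$.

Let $V_S$ be the lattice generated by the $\dlog x_j$, modulo their sum. Restriction gives a map of complexes $\Omega_0^\bullet|_S\to\Omega^\bullet_S\otimes\ext^\bullet V_S$. We denote by $G^q\Omega_0^\bullet$ the subcomplex of forms that restrict to zero on all strata of dimension $<q$.

\begin{definition}
We call $\cZ$, with a stratification, a \emph{linear degeneration} if:
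\begin{enumerate}
\item[(L1)] restriction induces isomorphisms
\[
\Gr_G^q\Omega_0^\bullet\simeq\bigoplus_{\dim S=q}\Omega^\bullet_{\bar S}(\log\partial S)(-\partial S)\otimes\ext^\bullet V_S;
\]
\item[(L2)] for all $S$ and $p$, the sheaf $\Omega^p_{\bar S}(\log\partial S)$ has no higher cohomology, the group $H^p(S(\CC),\ZZ(p))$ is torsion free, and taking de Rham classes identifies it with $H^0(\bar S,\Omega^p_{\bar S}(\log\partial S))$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:L1}
Condition \textup{(L1)} holds wherever the strata are those of a relative simple normal crossings divisor $\cZ_0+\cH$, off which the $x_j$ are invertible.
\end{lemma}

\begin{proof}
Another such choice of the $x_j$ changes the $\dlog x_j$ by sections of $\Omega^1_{\bar S}(\log\partial S)$, which does not affect the claim. So we may use \'etale coordinates $x_i,y_j,u_k$ with $t=\prod x_i$ and $\cH=\{\prod y_j=0\}$, and argue on affine space. There $\Omega_0^\bullet$ has a $\ZZ$-basis of products of three factors: a monomial not divisible by $t$, a product of some $dy_j$ and $du_k$, and a basis element of the exterior algebra on the $\dlog x_i$ modulo their sum. Each such form has a smallest stratum on which it does not vanish. This stratum is cut out by the $x_i$ that do not divide the monomial, and by the $y_j$ for which neither $y_j$ nor $dy_j$ occurs. The forms with smallest stratum $S$ restrict to a basis of the summand indexed by $S$ in (L1).
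\end{proof}

\subsection{Comparison of lattices}
Let $\Psi$ be the complex of integral nearby cycles on $\cZ_0(\CC)$. The stratification gives a spectral sequence
\begin{equation}\label{eq:ss}
E_1^{q,p}=\bigoplus_{\dim S=q}H_c^{p+q}(S(\CC),\Psi)\ \Longrightarrow\ H^{p+q}(Z_t,\ZZ).
\end{equation}
We write $G$ for the filtration of the abutment. Put $C^{p,q}=E_1^{q,p}\otimes\ZZ(p)$ and $H^{p,q}=H^q(C^{p,\bullet})$. The differential $d_k$ goes from bidegree $(p,q)$ to $(p-k+1,q+k)$.

\begin{proposition}\label{prop:lattice}
Let $\cZ$ be a linear degeneration.
\begin{enumerate}
\item $C^{p,\bullet}$ is a complex of free abelian groups of finite rank that represents $R\Gamma(\cZ_0,\Omega_0^p)$.
\item Over $\QQ$, the sequence \eqref{eq:ss} degenerates at $E_2$, and $G^q=W_{2p}=W_{2p+1}$ on $H^{p+q}$. The family is strongly unipotent.
\item The resulting isomorphism
\[
\Gr_F^pH_{\lim}^{p+q}=H^q(\cZ_0,\Omega_0^p)\otimes\CC\simeq H^{p,q}\otimes\CC=\Gr^W_{2p}H^{p+q}_{\lim}
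\]
is the canonical one, which passes through $F^p\cap W_{2p}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Steenbrink \cite{Ste}, $\Psi\otimes\CC$ is isomorphic to the analytic complex $\Omega_0^\bullet$, and the subcomplexes $\Omega_0^{\geq p}$ induce the limiting Hodge filtration. The complex $\Omega^\bullet_{\bar S}(\log\partial S)(-\partial S)$ resolves the extension by zero of $\CC_S$. By (L1), $G^q\Omega_0^\bullet$ is therefore acyclic on the strata of dimension $<q$, and it equals $\Omega_0^\bullet$ elsewhere. Hence the complexification of \eqref{eq:ss} is the spectral sequence of $(\Omega_0^\bullet,G)$.

Let $\dim S=q$. Each $x_j$ defines a class in $H^1(S,\Psi(1))$, represented by $\dlog x_j$. Cup products of these classes split $\Psi|_S$ as $\bigoplus_k\ext^kV_S(-k)[-k]$. So the contribution of $S$ to $C^{p,q}$ is
\begin{equation}\label{eq:contrib}
\bigoplus_kH_c^{q+p-k}(S(\CC),\ZZ(p-k))\otimes\ext^kV_S .
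\end{equation}
We now dualize (L2), by Serre duality over $\ZZ$ on one side and by Poincar\'e duality on the other. This shows that $\Omega^j_{\bar S}(\log\partial S)(-\partial S)$ has cohomology only in degree $q$, and that the de Rham isomorphism identifies this cohomology with the lattice $H_c^{q+j}(S(\CC),\ZZ(j))$. Comparing \eqref{eq:contrib} with (L1), we obtain
\[
R\Gamma(\cZ_0,\Gr_G^q\Omega_0^p)=C^{p,q}[-q].
\]

Consider over $\CC$ the maps of $G$-filtered complexes $\Omega_0^p[-p]\leftarrow\Omega_0^{\geq p}\to\Omega_0^\bullet$. The $E_1$ page of the middle complex consists of the rows of index $\geq p$ of \eqref{eq:ss}. That of the left complex consists of row $p$ alone. Both maps are the identity on row $p$. So the two differentials $d_1$ on $C^{p,\bullet}$ agree, which proves (1). The higher differentials vanish on row $p$ over $\CC$, since they do so for the middle complex. Moreover, every element of $H^{p,q}\otimes\CC$ lifts to $F^p\cap G^q$, and the images of the lift in $\Gr_F^p$ and $\Gr_G^q$ correspond under (1).

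It remains to identify $G$ with the weight filtration. By \cite{Sai}, \eqref{eq:ss} is rationally a spectral sequence of mixed Hodge structures. By (L2), $H^j(S)$ is of type $(j,j)$. Then \eqref{eq:contrib} shows that $E_1^{q,p}$ is of type $(p,p)$. This proves (2) and (3).
\end{proof}

Since $\Omega_0^d$ is the dualizing sheaf of $\cZ_0$ over $\ZZ$, part (1) and Serre duality give
\begin{equation}\label{eq:dual}
\Tors H^{p,q}\simeq\Tors H^{d-p,\,d+1-q},
\end{equation}
and the free quotients of $H^{p,q}$ and $H^{d-p,d-q}$ are dual lattices.

\subsection{The leading term}
From now on the smooth fibers are Calabi--Yau. By Proposition \ref{prop:lattice}, we have
$\det C^{p,\bullet}\otimes\CC=\bigotimes_q(\det\Gr^W_{2p}H^{p+q}_{\lim})^{(-1)^q}$, and $H^{d,0}$ is free of rank one.

\begin{definition}\label{def:cell}
Let $\xi_p$ be the distinguished trivialization of $\lambda(\Omega^p)$ given by a generator of $\det C^{p,\bullet}$, and put $\xi_\bcov=\bigotimes_p\xi_p^{(-1)^pp}$. Let $\xi_K$ be the distinguished section of $f_*K$ given by a generator of $H^{d,0}$.
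\end{definition}

\begin{theorem}\label{thm:leading}
Let $\cZ$ be a linear degeneration, and $\omega$ a nowhere vanishing relative $d$-form over $B^\times$. Let $\sum b_jD_j$ be its divisor as a section of $\Omega^d_{\cZ/B}(\log\cZ_0)$, and suppose that $\min b_j=0$. Then $\omega=\pm(1+O(t))\xi_K$, and
\[
\GRR(\xi_\bcov^{12\kappa})=\pm t^{\kappa a}(1+O(t))\,\xi_K^{\chi\kappa},\qquad
a=\sum_{i<j}\chi(D_{ij}^\circ)-\sum_jb_j\,\chi(D_j^\circ).
\]
\end{theorem}

\begin{proof}
\emph{The constant.} The ring $\ZZ[t,1/\delta]$ is factorial, so $\lambda(\Omega^p_{\cZ/B}(\log\cZ_0))$ has a generator $e_p$. The determinant of cohomology commutes with base change, so $e_p(0)$ generates $\det C^{p,\bullet}$. Over $\CC$, distinguished bases extend to bases of the logarithmic Hodge bundles at $t=0$ \cite[Rmk.~6.5]{EFM22}. By Proposition \ref{prop:lattice}(3),
\[
e_p=\pm(1+O(t))\,\xi_p .
\]
Since $\min b_j=0$, the form $\omega$ is non-zero on $\cZ_0\otimes\FF_\ell$ for every prime $\ell$. It therefore generates $H^{d,0}$, and $\omega=\pm(1+O(t))\xi_K$.

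Put $e=\bigotimes e_p^{(-1)^pp}$ and apply Theorem \ref{thm:ARR} over $B^\times$. We get $\GRR(e^{12\kappa})=u\,\omega^{\chi\kappa}$, where $u$ is a unit of $\ZZ[t,1/(t\delta)]$. Thus $u=t^mu_0$ with $u_0$ a unit of $\ZZ[t,1/\delta]$, and so $u_0(0)=\pm1$. For any other choice of $(\kappa,\GRR)$ over $\QQ$, the leading coefficient of $u$ is rational and has a power equal to $\pm1$, so it is again $\pm1$.

\emph{The exponent.} Fix a prime $\ell$, put $R=\ZZ[1/\delta(\ell)]$, and let $Y\to\Spec R$ be the fiber of $\cZ$ at $t=\ell$. Note that $\ell\nmid\delta(\ell)$. The scheme $Y$ is regular, and it is smooth over $R$ away from the fiber $F=\sum D_j$ above $\ell$. Let $T$ be the dual of $\Omega^1_{Y/R}(\log F)$, with a K\"ahler metric. The inclusion $\Omega^1_{Y/R}\subset T^\vee$ has cokernel $(\bigoplus\cO_{D_j})/\cO_F$. Give the $\cO(D_j)$ their trivial metrics. Since $F^2=0$, the arithmetic Todd class of $Y/R$ is
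\[
\widehat\Td(T)\,\Td(F)^{-1}\prod_j\Td(D_j)=\widehat\Td(T)\Bigl(1+\frac1{12}\sum_{i<j}D_iD_j+\cdots\Bigr).
\]
We apply \cite[Thm.~7]{GS} to $\sum(-1)^pp\,\ext^pT^\vee$, using the identity
\begin{equation}\label{eq:chtd}
\mathrm{ch}\Bigl(\sum_p(-1)^pp\,\ext^pT^\vee\Bigr)\Td(T)=-c_{d-1}+\frac d2c_d-\frac1{12}c_1c_d+\cdots .
\end{equation}
The archimedean terms are the same as in the smooth case \cite[proof of Thm.~2.3]{EFM22}: the $R$-genus does not contribute, and the change of metric on $K$ turns the Quillen metric into the Quillen-BCOV metric. The new terms lie above $\ell$. They come from the divisor of $\omega$ and from the products $D_iD_j$. The degree of $c_d(T)$ on $D_j$ is $\chi(D_j^\circ)$, and that of $c_{d-1}(T)$ on $D_i\cap D_j$ is $\chi(D_{ij}^\circ)$. Hence
\[
12\,\widehat c_1(Re,h_{Q,\bcov})=\chi\,\widehat c_1(R\omega,h_{L^2})-a[\ell]
\quad\text{in }\widehat{\mathrm{CH}}{}^1(\Spec R)_\QQ .
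\]
This says that $\log|u(\ell)|-\kappa a\log\ell$ is a rational combination of logarithms of primes dividing $\delta(\ell)$. As $u_0(\ell)\in R^\times$, we conclude that $m=\kappa a$.
\end{proof}

When all $b_j$ vanish, the value of $a$ agrees with \cite[Thm.~A]{EFM21}.

\section{Integral models of toric mirror families}\label{sec:toric}

We now show that toric mirror families give linear degenerations, and we evaluate their exponent. This proves Theorem A, except for parts (2) and (3). We refer to \cite{CLS} for standard facts on toric varieties. The computations of line bundle cohomology that we use are made weight by weight, and are valid over $\ZZ$.

\subsection{The setting}\label{ss:setting}
Let $N$ and $M$ be dual lattices of rank $n$. Let $\Sigma$ be a projective simplicial fan in $N_\RR$, with primitive ray generators $v_\rho$, $\rho\in I$, toric variety $P$ and toric divisors $D_\rho$. Let $I=I_1\sqcup\dots\sqcup I_r$ be a partition such that the $L_i=\sum_{\rho\in I_i}D_\rho$ are nef Cartier divisors. We assume that their general complete intersection $X$ is a Calabi--Yau manifold of dimension $d=n-r\geq1$.

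On the torus with character lattice $N$, consider
\[
f_i=1-\sum_{\rho\in I_i}a_\rho x^{v_\rho},\qquad
\omega=\operatorname{Res}\frac{\dlog x_1\wedge\dots\wedge\dlog x_n}{f_1\cdots f_r}.
\]
Let $\Sigma'$ be a smooth projective fan in $M_\RR$ that refines the normal fans of the Newton polytopes of the $f_i$. On its toric variety, the monomials of $f_i$ generate a line bundle, of which $f_i$ is a section. The mirror $Z_a$ is the common zero locus of these sections \cite{Bat94,BB}. The two cases of Theorem A are:
\begin{enumerate}
\item[(I)] $\Sigma$ is smooth, and the general $Z_a$ is a Calabi--Yau manifold.
\item[(II)] $n=4$, $r=1$, the $v_\rho$ are all the non-zero lattice points of a reflexive polytope $\Delta$, and $\Sigma$ comes from a triangulation of $\partial\Delta$. The fan $\Sigma'$ is obtained from such a fan for the polar polytope, by subdividing its singular cones.
\end{enumerate}
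In case (II), all cones of dimension $\leq3$ are smooth. The singular points of the two toric varieties miss the hypersurfaces, so $X$ and $Z_a$ form the usual Batyrev pair.

Let $w\in\ZZ^I$ be such that $D_w=\sum w_\rho D_\rho$ is ample. The family $Z_t$ is given by $a_\rho=t^{w_\rho}$. For $(u,h)\in M_\RR\times\RR_{\geq0}$, put
\[
m_i(u,h)=\min\Bigl(0,\ \min_{\rho\in I_i}\bigl(\langle u,v_\rho\rangle+hw_\rho\bigr)\Bigr).
\]
The monomials of $f_i$ that attain this minimum are called \emph{initial} at $(u,h)$. Let $\varphi_i$ and $\varphi_w$ be the piecewise linear functions on $\Sigma$ whose values at $v_\rho$ are the coefficients of $D_\rho$ in $L_i$ and in $D_w$. They are convex, and $\varphi_w$ is strictly convex.

\begin{lemma}\label{lem:initial}
Let $(u,h)\neq0$. Suppose that $h>0$, or that all $L_i$ are ample. Then the $v_\rho$ whose monomials are initial at $(u,h)$ span a cone of $\Sigma$.
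\end{lemma}

\begin{proof}
The function $u+h\varphi_w-\sum m_i(u,h)\varphi_i$ is non-negative, and vanishes at exactly these $v_\rho$. It is strictly convex, because some $m_i$ is negative when $h=0$. So its zero set is a cone of $\Sigma$.
\end{proof}

\subsection{Construction of the model}
A \emph{pair of pants} is the complement in $\PP^k$ of the $k+2$ hyperplanes $y_j=0$ and $\sum y_j=0$.

\begin{lemma}\label{lem:pants}
Let $Y$ be a smooth toric scheme, with a projective toric morphism onto $Y_0=\Spec\ZZ$ or $\Aff^1_\ZZ$. Let $g_1,\dots,g_r$ be Laurent polynomials with coefficients $\pm1$, such that the monomials of each generate a line bundle $\cL_i$ on $Y$. Divide each $g_i$ by one of its terms, and suppose that all the remaining terms together are part of a coordinate system of the torus relative to $Y_0$. Then the zero scheme $V\subset Y$ is transversal to the toric strata, and
\[
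R\Gamma(V,\Omega^p_{V/Y_0}(\log))=H^p(\Pi(\CC),\ZZ(p))\otimes\cO(Y_0).
\]
Here the poles are along the whole toric boundary, and $\Pi$ is the variety that the $g_i$ define in the relative torus. It is empty or a product of pairs of pants and a torus.
\end{lemma}

\begin{proof}
The restrictions of the $g_i$ to any orbit are again of the same form, which gives transversality. The bundle $\Omega^1_{V/Y_0}(\log)$ is the cokernel of the map $(dg_i)$ from $\bigoplus\cL_i^{-1}$ to a trivial bundle. It is thus compatible with pullback under a smooth toric modification $\pi\colon Y'\to Y$. The Koszul resolutions show that $R\pi_*\cO_{V'}=\cO_V$. So the left hand side does not depend on $Y$, and we may take for $Y$ a product of projective spaces over $Y_0$. By the K\"unneth formula we reduce to $\mathbb G_m$, which is clear, and to a pair of pants in $\PP^k$. For the latter and $p\leq k$, the resolution
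\[
0\to\cO(-p)\to\dots\to\ext^{p-1}\ZZ^{k+1}\otimes\cO(-1)\to\ext^p\ZZ^{k+1}\otimes\cO\to\Omega^p(\log)\to0
\]
gives $R\Gamma=\ext^p\ZZ^{k+1}$. This is $H^p(\Pi,\ZZ(p))$, since $\Pi\subset\mathbb G_m^{k+1}$ has the homotopy type of the $k$-skeleton of the compact torus.
\end{proof}

\begin{proposition}\label{prop:model}
After replacing $w$ by a multiple, the family $Z_t$ extends to a linear degeneration, on which $\omega$ satisfies the hypotheses of Theorem \ref{thm:leading}. The original family is strongly unipotent.
\end{proposition}

\begin{proof}
\emph{The ambient scheme.} For a maximal cone $\sigma\in\Sigma$, define $u_\sigma$ by $u_\sigma=-\varphi_w$ on $\sigma$. After scaling $w$, we have $u_\sigma\in M$. In case (II), let $F$ be the facet of $\Delta$ containing the generators of $\sigma$, and let $u_F\in M$ be equal to $-1$ on $F$. The cone $C_\sigma$ spanned by $(u_\sigma,1)$ and $(u_F,0)$ is smooth.

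Start from the fan of common domains of linearity of the $m_i$. It contains the rays $(u_\sigma,1)$ and, in case (II), the cones $C_\sigma$. Take the regular subdivision defined by a strictly convex support function on the rays of $\Sigma'\times0$, and by zero on the other rays. Then resolve it without changing its smooth cones \cite[Thm.~11.1.9]{CLS}. The part at $h=0$ is now $\Sigma'$. Every cone is the product of a cone of $\Sigma'$ and of a cone whose rays all have $h>0$. Scaling $w$ amounts to passing to a lattice $M\times k\ZZ$, and this preserves these product decompositions. By \cite[Ch.~III, Thm.~4.1]{KKMS}, for a suitable $k$ the cones of the second kind have a projective subdivision into smooth cones with ray generators at height one. We extend it by taking products. None of these steps subdivides a cone $C_\sigma$.

We obtain a smooth toric scheme $\cT$, projective over $\Aff^1_\ZZ$, with reduced central fiber $\cT_0$. The monomials of $f_i$ generate a line bundle $\cL_i$. Let $\cZ\subset\cT$ be the zero scheme of the $f_i$, and let $\cH$ be its intersection with the toric divisors $\cT_u$ of the rays $u$ of $\Sigma'$.

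\emph{Transversality.} Call a point of $\cZ$ transversal if the map
\begin{equation}\label{eq:jac}
M\otimes\cO_\cZ\longrightarrow E=\bigoplus_i\cL_i|_\cZ,\qquad u\longmapsto(\partial_uf_i)_i,
\end{equation}
is surjective there, where $\partial_ux^v=\langle u,v\rangle x^v$. This is an open condition. Near such a point, $\cZ$ is smooth over $\ZZ$, it is smooth over $\Aff^1$ away from $t=0$, and $\cZ_0+\cH$ has relative simple normal crossings. The kernel $T$ of \eqref{eq:jac} is dual to $\Omega^1_{\cZ/\Aff^1}(\log(\cZ_0+\cH))$.

On an orbit $O\subset\cT_0$, each $f_i$ restricts to the sum of its initial monomials. If the cone of Lemma \ref{lem:initial} is smooth, then all points of $\cZ\cap O$ are transversal. Lemma \ref{lem:pants}, applied to $\bar O$, gives (L2) for $\cZ\cap O$. In case (I) this covers all orbits. We take the non-empty $\cZ\cap O$ as strata and monomials as the equations $x_j$. Then (L1) holds by Lemma \ref{lem:L1}.

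\emph{Case} (II). We use the same strata, except where the initial $v_\rho$ span a maximal cone $\sigma$. This happens on two orbits, those of $(u_\sigma,1)$ and of $C_\sigma$. They form the central fiber of the chart of $C_\sigma$, which is $\mathbb G_m^3\times\Aff^2_{y,t}$. In this chart the equation is $y-g_\sigma+O(t)$, where $g_\sigma$ is a Laurent polynomial on $\mathbb G_m^3$ with four terms. Transversality may fail on $\{g_\sigma=0\}$, in characteristics dividing the index of $\sigma$. Nevertheless $\cZ\to\Aff^1$ is smooth there. We take the whole graph $S_\sigma=\{y=g_\sigma\}\simeq\mathbb G_m^3$ as a single stratum.

Write $D=\bar S_\sigma$ and $\partial=\partial S_\sigma$, and let $H\subset D$ be the closure of $\{g_\sigma=0\}$. Condition (L1) is obvious on $S_\sigma$. Near $\partial$ all points are transversal, so Lemma \ref{lem:L1} applies to the finer stratification by orbits. Condition (L1) for ours then follows from the exact sequence
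\[
0\to\Omega^p_D(\log(\partial+H))(-\partial-H)\to\Omega^p_D(\log\partial)(-\partial)\to\Omega^p_H(\log\partial)(-\partial)\to0 .
\]

For (L2), note that the Newton polytope of $y-g_\sigma$ is a pyramid of lattice height one. Hence the closure $D'$ of $S_\sigma$ in the toric scheme of this pyramid is isomorphic to the toric threefold of its base. Let $H'\subset D'$ be the zero scheme of $g_\sigma$, and $N_F=u_F^\perp\subset N$. The map $\pi\colon D\to D'$ is an isomorphism over $\mathbb G_m^3$. As in Lemma \ref{lem:pants}, $R\pi_*\cO_D=\cO_{D'}$ and $R\pi_*\cO_H=\cO_{H'}$. Near the toric boundary of $D'$, the sheaves
\[
Q=\coker(\cL_1^{-1}\to N\otimes\cO_{D'}),\qquad Q'=\coker(\cL_1^{-1}\to N_F\otimes\cO_{H'})
\]
are vector bundles. They pull back to $\Omega^1_D(\log(\partial+H))$ and $\Omega^1_H(\log\partial)$. By the residue sequence along $H$, the complex $R\pi_*\Omega^p_D(\log\partial)$ is there the kernel of the surjection $\ext^pQ\to\ext^{p-1}Q'$. Since $Q/(N_F\otimes\cO_{D'})=\cO_{H'}$, this kernel is $\ext^pN_F\otimes\cO_{D'}$. So the natural map $\ext^pN_F\otimes\cO_{D'}\to R\pi_*\Omega_D^p(\log\partial)$ is an isomorphism everywhere. As $R\Gamma(D',\cO)=\ZZ$, this proves (L2).

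\emph{The base.} Consider the points of $\cZ$ that are transversal or, in case (II), that lie in the chart of some $C_\sigma$ and are smooth over $\Aff^1$. They form an open set containing $\cZ_0$. By properness, its complement has closed image in $\Aff^1_\ZZ$, disjoint from $\{t=0\}$. The ideal of this image therefore contains some $\delta$ with $\delta(0)=1$. This defines $B$.

\emph{The volume form.} As a logarithmic form, $\omega$ is the section $1$ of $\det E$. It vanishes to order $-\sum m_i(u,h)$ on the divisor of the ray $(u,h)$. For $h=0$ this order is at least one, so $\omega$ is regular on the smooth fibers. If the order exceeds one, then $\cZ\cap\cT_u$ misses the general complex fiber, which is Calabi--Yau. Being flat over $B$ by transversality, it is empty. Thus $\omega$ has no zeros over $B^\times$. For $h=1$ we get $b_j\geq0$. Since $L_1\cdots L_r=[X]\neq0$, some maximal cone $\sigma$ contains a ray from each $I_i$. The component given by $(u_\sigma,1)$ is then non-empty and has $b_j=0$.

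\emph{The monodromy.} The family for $kw$ is the pullback of that for $w$ under $t\mapsto t^k$. The deck group acts on $\cZ_\CC$ through the torus of $\cT$. It preserves the strata and fixes $\dlog$ of every monomial, so it acts trivially on the $C^{p,q}\otimes\CC$, and hence on $H^*(\cZ_0,\Omega_0^\bullet)\otimes\CC$. This action is the semisimple part of the monodromy for $w$, which is therefore trivial.
\end{proof}

\subsection{The exponent}

\begin{proposition}\label{prop:exponent}
For this degeneration, $a=(-1)^{d+1}\int_Xc_{d-1}(X)D_w$ and $\chi=(-1)^d\chi(X)$.
\end{proposition}

\begin{proof}
For a prime $\ell$ and $k=1,2$, let $V_k(\ell)$ be $\ell^d$ times the volume of $Z_{\ell^k}(\QQ_\ell)$ for $|\omega|$. Sorting points by their reduction to $\cZ_0(\FF_\ell)$, we find
\[
V_1=\sum_j\#D_j^\circ(\FF_\ell)\,\ell^{-b_j},\qquad
V_2=\sum_j\#D_j^\circ(\FF_\ell)\,\ell^{-2b_j}+(\ell-1)\sum_{i<j}\#D_{ij}^\circ(\FF_\ell)\,\ell^{-b_i-b_j}.
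\]
The number of points of each stratum is a polynomial in $\ell$, whose value at $1$ is its Euler characteristic. So the $V_k$ are Laurent polynomials, and
\begin{equation}\label{eq:Vder}
V_1(1)=\chi,\qquad V_2'(1)-V_1'(1)=a.
\end{equation}

We compute again, sorting the points of the torus by their valuation $u\in M$. Let $\nu_i$ be the number of initial monomials of $f_i$ at $(u,k)$, and $m_i=m_i(u,k)$. If the cone of Lemma \ref{lem:initial} is smooth, then by Hensel's lemma the contribution of $u$ is
\begin{equation}\label{eq:u}
(\ell-1)^n\prod_i\ell^{m_i-1}\bigl(1-(1-\ell)^{1-\nu_i}\bigr).
\end{equation}
In case (II), the remaining $u$ lie on the half-lines $ku_\sigma+\ZZ_{\geq0}u_F$. Each half-line contributes $\#S_\sigma(\FF_\ell)=(\ell-1)^3$. This is also the sum of \eqref{eq:u} over it, since $(\nu_1,m_1)$ runs through $(5,0),(4,-1),(4,-2),\dots$. So in both cases $V_k$ is the sum of \eqref{eq:u} over $M$.

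Put $\epsilon(j)=0$, $(1-\ell)^{-1}$, $1$ for $j<0$, $j=0$, $j>0$ respectively, and $c_j=(1-\ell^{-1})\ell^{-j}\epsilon(j)$. By summing a geometric series, the $i$-th factor of \eqref{eq:u} equals
\[
\sum_{j\geq0}c_j\prod_{\rho\in I_i}\epsilon\bigl(\langle u,v_\rho\rangle+kw_\rho+j\bigr).
\]
For an ample Cartier divisor $A=\sum e_\rho D_\rho$, the Bott--Danilov formula for reflexive differentials reads
\[
\sum_p(-\ell)^p\chi(P,\Omega^p_P(A))=(1-\ell)^n\sum_{u\in M}\prod_\rho\epsilon\bigl(\langle u,v_\rho\rangle+e_\rho\bigr).
\]
We apply it to $A=kD_w+\sum j_iL_i$ and sum over the $j_i$. The sums converge absolutely, and $\sum c_jx^j=-(1-x^{-1})/(1-\ell x^{-1})$. Hence
\begin{align*}
V_k&=(-1)^{n+r}\chi\Bigl(P,\ \sum_p(-\ell)^p\,\Omega^p_P(kD_w)\prod_i\frac{1-\cO(-L_i)}{1-\ell\,\cO(-L_i)}\Bigr)\\
&=(-1)^d\sum_p(-\ell)^p\chi(X,\Omega_X^p(kD_w)).
\end{align*}
The second equality follows from the Koszul and conormal sequences of $X$, which lies in the smooth locus of $P$. By Hirzebruch--Riemann--Roch and \eqref{eq:chtd}, $V_k(1)=(-1)^d\chi(X)$ and
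$V_k'(1)=(-1)^d\bigl(\frac d2\chi(X)-k\int_Xc_{d-1}D_w\bigr)$. We conclude by \eqref{eq:Vder}.
\end{proof}

Pullback under $t\mapsto t^k$ respects $\GRR$ and identifies distinguished trivializations. So Theorem \ref{thm:leading}, with Propositions \ref{prop:model} and \ref{prop:exponent}, proves the first assertion of Theorem A and part (1).

\section{Torsion and the value of the constant}\label{sec:torsion}

To finish the proof of Theorem A, we compare the $\xi$'s with the $\eta$'s. This requires the torsion of the groups $H^{p,q}$. We keep the model of Proposition \ref{prop:model}.

\subsection{Ample partitions}
Let $\KS$ denote the logarithmic Kodaira--Spencer map along $t\,d/dt$.

\begin{proposition}\label{prop:ample}
In case \textup{(I)}, suppose that the $L_i$ are ample.
\begin{enumerate}
\item Let $q>p$. If $p+q\neq d$, then $H^{p,q}=0$. If $p+q=d$, there is an isomorphism $H^{p,q}\simeq H^{2r+2q}(P,\ZZ)$ that sends $\KS^q\omega$ to $\pm[X]\cdot D_w^q$.
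\item The groups $H^{p,q}$ and $H^*(Z_t,\ZZ)$ are torsion free, and $H^{p,q}=\Gr^W_{2p}H^{p+q}(Z_t,\ZZ(p))$.
\end{enumerate}
In particular $\xi_\bcov=\pm\eta_\bcov$ and $\xi_K=\pm\eta_{d,0}$, which proves Theorem \textup{A(2)}.
\end{proposition}

\begin{proof}
\emph{Adding poles.} Residues give a resolution, by sheaves flat over $B$,
\[
0\to\Omega^p_{\cZ/B}(\log\cZ_0)\to\Omega^p_{\cZ/B}(\log)\to\bigoplus_{\dim\tau=1}\Omega^{p-1}_{\cH_\tau/B}(\log)\to\dots\to\bigoplus_{\dim\tau=p}\cO_{\cH_\tau}\to0 .
\]
Here $\cH_\tau$ is the closed stratum of $\cH$ given by $\tau\in\Sigma'$, and $(\log)$ refers to the whole toric boundary. By Lemma \ref{lem:initial} with $h=0$, Lemma \ref{lem:pants} applies to $\cH_\tau$ for all $\tau\neq0$. So the corresponding terms have cohomology only in degree zero, also after restriction to $t=0$. It follows that
\[
H^{p,q}=H^q(\cZ_0,\Omega^p_{\cZ/B}(\log))\qquad\text{for }q>p.
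\]

\emph{A Koszul complex.} For $\mathbf k\in\ZZ_{\geq0}^r$, the bundle $\cL^{\mathbf k}=\bigotimes\cL_i^{k_i}$ on $\cT$ has no higher cohomology. Its sections are spanned by the $t^jx^v$ with $\varphi_i(v)\leq k_i$ and $j\geq\varphi_w(v)$. Let $s_i=1$ and $y_\rho=t^{w_\rho}x^{v_\rho}$, $\rho\in I_i$, be the monomial sections of $\cL_i$. As $\Sigma$ is smooth, each $t^jx^v$ as above is uniquely a product of powers of $t$, of the $s_i$, and of $y_\rho$'s from a single cone. As $\varphi_w$ is strictly convex, any other product of $y_\rho$'s is divisible by $t$. Therefore
\[
\bigoplus_{\mathbf k\geq0}R\Gamma(\cT_0,\cL^{\mathbf k})=A[s_1,\dots,s_r],
\]
where $A$ is the Stanley--Reisner ring of $\Sigma$ in the $y_\rho$. The $f_i=s_i-\sum_{I_i}y_\rho$ form a regular sequence with quotient $A$. So $R\Gamma(\cZ_0,\cL^{\mathbf k})=A_{\mathbf k}$ when all $k_i\geq1$. Let $A_+\subset A$ be the sum of these pieces, graded by total degree.

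Put $k=d-p$. The bundle $\Omega^p_{\cZ/B}(\log)=\ext^kT\otimes\det E$ has, by \eqref{eq:jac}, a right resolution with terms $\ext^{k-j}M\otimes\Sym^jE\otimes\det E$. Taking sections on $\cZ_0$, we get
\[
H^q(\cZ_0,\Omega^p_{\cZ/B}(\log))=\Tor_{k-q}^{\Sym M}(A_+,\ZZ)_{r+k},
\]
where $u\in M$ acts by $\sum\langle u,v_\rho\rangle y_\rho$.

We claim that $A_+$ may be replaced by $A$ when $q\geq1$. For $J\subset\{1,\dots,r\}$, let $A^J$ be the quotient of $A$ by the $y_\rho$ with $\rho\in\bigcup_{i\in J}I_i$. The sequence
\[
0\to A/A_+\to\bigoplus_{|J|=1}A^J\to\dots\to\bigoplus_{|J|=r}A^J\to0
\]
is exact, as one checks monomial by monomial. The $v_\rho$ with $\rho\notin I_i$ span a cone, namely the zero set of the strictly convex function $\varphi_i$. So for $J\neq\emptyset$, the ring $A^J$ is the quotient of $\Sym M$ by part of a basis of $M$, and $\Tor_j(A^J,\ZZ)$ lies in degree $j$. Hence $\Tor_j(A/A_+,\ZZ)$ vanishes in degrees $\geq j+r$, and the claim follows.

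Now $A$ is free over $\Sym M$, with $A/MA=H^*(P,\ZZ)$. This gives the groups in (1). The form $\omega$ corresponds to $s_1\cdots s_r$, whose class is $[X]$. The Kodaira--Spencer class in $H^1(T)$ is the boundary of $(t\,\partial f_i/\partial t)_i\in H^0(E)$. On the resolutions it therefore acts as multiplication by $\pm\sum w_\rho y_\rho$. This proves (1).

\emph{Torsion.} By (1), $H^{p,q}$ is torsion free for $q>p$. If $q\leq p$, then $d+1-q>d-p$, so it is torsion free by \eqref{eq:dual}. The higher differentials of \eqref{eq:ss} vanish rationally, hence integrally. Thus $G$ has torsion free graded pieces, and it is the filtration induced by $W$ on integral cohomology.
\end{proof}

\subsection{Batyrev threefolds}
In case (II), let $I^\circ\subset I$ index the $v_\rho$ that are not interior to a facet of $\Delta$.

\begin{lemma}\label{lem:threefold}
The groups $H^{0,q}$ are $\ZZ,0,0,\ZZ$ for $q=0,\dots,3$. The group $H^{1,2}$ is torsion free, and $H^{1,3}\simeq N/\langle v_\rho:\rho\in I^\circ\rangle$.
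\end{lemma}

\begin{proof}
Write $\cL=\cL_1$ and $\Omega=\Omega^1_{\cT/\Aff^1}(\log\cT_0)|_{\cT_0}$, and keep the notation $s=s_1$ and $y_\rho$ for the monomial sections. We use the exact sequences
\[
0\to\Omega\to N\otimes\cO_{\cT_0}\to\bigoplus_u\cO_{\cT_{u,0}}\to0,\qquad
0\to\cL^{-1}|_{\cZ_0}\to\Omega|_{\cZ_0}\to\Omega_0^1\to0 .
\]
On $\cT$ the polytope of $\cL$ is $\Delta$, and on $\cT_u$ it is a face of $\Delta$. In each case $R\Gamma(\cO)=\ZZ[t]$. For $k>0$, the cohomology of $\cL^{-k}$ lies in the degree equal to the dimension of the polytope. It is free over $\ZZ[t]$, with basis indexed by the interior lattice points of the $k$-th dilate.

This gives $H^{0,q}$. It also shows that $\cL^{-1}|_{\cZ_0}$ has free cohomology, concentrated in degree three, and that
\[
H^2(\cZ_0,\Omega)=\bigoplus_uH^1(\cZ_0\cap\cT_u,\cO)=\bigoplus_uH^2(\cT_{u,0},\cL^{-1})
\]
is free. By the second sequence, $H^{1,2}$ is torsion free.

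The group $H^{1,3}$ is the cokernel of $H^3(\cZ_0,\cL^{-1})\to H^3(\cZ_0,\Omega)=H^4(\cT_0,\Omega\otimes\cL^{-1})$. The target is free, being an extension of $N$ by $\bigoplus_uH^3(\cT_{u,0},\cL^{-1})$. With $K=\det\Omega$, the transposed map is
\[
H^0(\cT_0,\Omega^\vee\otimes K\otimes\cL)\longrightarrow H^0(\cT_0,K\otimes\cL^2)/(sf_1),
\]
and it is given by differentiating $f_1$. Its target has basis $sy_\rho$, $\rho\in I$. Its source is the direct sum of the vector fields $s\partial_u$, $u\in M$, and of the $\ZZ\,y_\rho\partial_{u_F}$ for $v_\rho$ interior to a facet $F$. The images of these fields are
\[
-\sum_{\rho'}\langle u,v_{\rho'}\rangle sy_{\rho'}
\qquad\text{and}\qquad
y_\rho\Bigl(s-\sum_{\rho'}(1+\langle u_F,v_{\rho'}\rangle)y_{\rho'}\Bigr)=sy_\rho .
\]
In the last equality we used that $y_\rho y_{\rho'}=0$ on $\cT_0$ if $v_{\rho'}\notin F$, since no cone contains both vectors. The transposed map is thus injective, with cokernel $\ZZ^{I^\circ}/M$. Dualizing gives the claim.
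\end{proof}

\begin{proof}[Proof of Theorem \textup{A(3)}]
We use two results of \cite{BK}. The group $N/\langle v_\rho:\rho\in I^\circ\rangle$ is $\pi_1(X)$. Moreover $\Tors H^3(Z_t,\ZZ)\simeq\Tors H^2(X,\ZZ)$, as is verified there for all four-dimensional reflexive polytopes. With Lemma \ref{lem:threefold} and Poincar\'e duality, we see that $H^{1,3}$, $\Tors H^3(Z_t,\ZZ)$ and $\Tors H^4(Z_t,\ZZ)$ have the same order $\beta$.

By Lemma \ref{lem:threefold} and \eqref{eq:dual}, the only torsion among the $H^{p,q}$ is that of $H^{1,3}$ and $H^{2,1}$, of order $\beta$, and that of $H^{1,1}$ and $H^{2,3}$, of some order $\alpha$. Also $H^{2,0}=H^{3,1}=0$. The higher differentials of \eqref{eq:ss} have finite image, so the only possible non-zero ones land in $H^{1,3}$. The resulting quotient of $H^{1,3}$ is $\Tors H^4(Z_t,\ZZ)$, of order $\beta$. Hence \eqref{eq:ss} degenerates at $E_2$. In particular $H^2(Z_t,\ZZ(1))=H^{1,1}$ and $\alpha=|\Tors H^2(Z_t,\ZZ)|$.

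We claim that $H^{p,q}/\mathrm{torsion}$ is the lattice defining $\eta_{p,q}$. This is clear for $p+q\neq3$, where at most one graded piece has positive rank. In degree three, $G^2$ and $G^2/G^3$ are torsion free. So $\Tors H^3$ injects into $\Tors(H^3/G^2)\simeq\Tors H^{2,1}$, and this injection is bijective because the orders agree. Therefore $G^2$ is saturated in $H^3/\mathrm{torsion}$, as are $G^3$ and $G^1$. The claim follows.

The determinant of a finite abelian group $\Phi$, seen as a perfect complex, is the lattice $|\Phi|^{-1}\ZZ\subset\QQ$. All the torsion above lies in odd degree $q$. So for $p=1,2$ we have $\xi_p=\pm\alpha\beta\bigotimes_q\eta_{p,q}^{(-1)^q}$, and for $p=3$ the factor $\alpha\beta$ is absent. Hence $\xi_\bcov=\pm\alpha\beta\,\eta_\bcov$ and $\xi_K=\pm\eta_{3,0}$. Now apply Theorem A(1).
\end{proof}

\section{The BCOV invariant of the mirror of a complete intersection}\label{sec:ci}

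We now prove the Main Theorem. Let $X\subset\PP^n$ have multidegree $(l_1,\dots,l_r)$, with $l_i\geq2$ and $\sum l_i=n+1$. Put $\mu=\prod l_i^{l_i}$, and let $H$ be the hyperplane class.

\subsection{The mirror family}
Take $P=\PP^n$, $I=\{0,\dots,n\}$, $|I_i|=l_i$ and $D_w=D_0$, and write $z$ for the parameter. In the torus, the mirror $Z_z$ is given by
\[
\sum_{\rho\in I_i}y_\rho=1\quad(1\leq i\leq r),\qquad y_0\cdots y_n=z .
\]

\begin{lemma}\label{lem:family}
The fan $\Sigma'$ can be chosen so that we are in case \textup{(I)}. The family is then smooth over $U=\Aff^1\setminus\{0,1/\mu\}$. The fiber at $1/\mu$ has a single ordinary double point, and the total space is smooth there.
\end{lemma}

\begin{proof}
Consider the cone of $(e,k)\in\RR_{\geq0}^I\times\RR^r_{\geq0}$ with $\sum e_\rho=\sum l_ik_i$. Its slice $\sum k_i=1$ is obtained from a unit simplex by adding coordinates $e_1,\dots,e_n$ one at a time, each bounded by $0$ and by an integral affine function of the previous ones. It is thus a Nakajima polytope, and has a regular unimodular triangulation \cite{DHZ}. The map $k_i=-m_i(u,0)$, $e_\rho=\langle u,v_\rho\rangle+k_i$ for $\rho\in I_i$, identifies each cone of the common normal fan with a face of this cone, compatibly with lattices. Pulling back the triangulation gives a smooth projective fan $\Sigma'$, with $-\sum m_i(u,0)=1$ on every ray generator. So $\omega$ has no zeros. The fibers are connected by the Koszul resolution and toric vanishing, because any sum of $j$ of the Newton polytopes has dimension $>j$.

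By Lemmas \ref{lem:initial} and \ref{lem:pants}, $Z_z$ is smooth along the toric boundary for all $z\neq0$. In the torus, the function $\prod y_\rho$ on $\{\sum_{I_i}y_\rho=1\}$ has the single critical point $y_\rho=1/l_i$. It is non-degenerate, with critical value $1/\mu$.
\end{proof}

By the birational invariance of $\tau_\bcov$ \cite{FZ}, the BCOV invariant does not depend on the choice of $\Sigma'$.

\subsection{The Hodge bundles}
Put $\Theta=z\,d/dz$ and define
\[
F_0(\varepsilon,z)=\sum_{m\geq0}z^m\frac{\prod_i\prod_{j=1}^{l_im}(l_i\varepsilon+j)}{\prod_{j=1}^m(\varepsilon+j)^{n+1}},\qquad
I_k(z)=F_k(0,z),\qquad F_{k+1}=\Bigl(1+\frac\Theta\varepsilon\Bigr)\frac{F_k}{I_k}.
\]
Then $I_k(0)=1$, and the mirror map is $q=z\exp(\partial_\varepsilon F_0(0,z)/I_0)$. The coefficients of $1,\dots,\varepsilon^d$ in $z^\varepsilon F_0$ form a basis of solutions of
\begin{equation}\label{eq:PF}
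\Theta^{d+1}-\mu z\prod_i\prod_{j=1}^{l_i-1}(\Theta+j/l_i).
\end{equation}
This operator is irreducible \cite{BH}, and $(2\pi i)^dI_0$ is the period of $\omega$ over an integral cycle \cite{BvS}. Let $\omega_k$ be the class of $\nabla_\Theta^k\omega$ in $R^kf_*\Omega^{d-k}$, and put
\[
\widetilde\omega_k=\omega_k/(I_0\cdots I_k).
\]
We write $\langle\alpha,\beta\rangle=(2\pi i)^{-d}\int\alpha\wedge\beta$ for the Serre pairing. By Proposition \ref{prop:ample}, for $k>d/2$ the limit $\omega_k(0)$ is $\deg X$ times a generator of $H^{d-k,k}$. Since $\omega(0)$ generates $H^{d,0}$, for every $k$
\begin{equation}\label{eq:yukawa}
\langle\omega_k,\omega_{d-k}\rangle(0)=\pm\langle\omega_0,\omega_d\rangle(0)=\pm\deg X .
\end{equation}

\begin{lemma}\label{lem:hodge}
\begin{enumerate}
\item The cohomology outside degree $d$ is of type $(p,p)$. There is an orthogonal decomposition of real variations $R^df_*\CC=\MM\oplus\VV$, where $\VV$ is of type $(d/2,d/2)$ and the $\omega_k$ trivialize the Hodge bundles of $\MM$ over $U$.
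\item The sections $\widetilde\omega_k$ are distinguished.
\item As $x=1-\mu z\to0$, we have $\log\|\omega_k\|=\nu_k\log|x|+o(\log|x|)$, where $\nu_k=0$, $-1/2$, $-1$ for $k<d/2$, $k=d/2$, $k>d/2$ respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Proposition \ref{prop:ample} and Hodge symmetry, for $p\neq q$ the number $h^{p,q}$ is $1$ if $p+q=d$ and $0$ otherwise. Let $\MM$ be the smallest flat subbundle containing $\omega$. By Deligne's semisimplicity theorem and $h^{d,0}=1$, it is an irreducible complex subvariation of the primitive cohomology. So the periods of $\omega$ form an irreducible local system, isomorphic to $\MM^\vee$. It contains $I_0$, hence it is the solution sheaf of \eqref{eq:PF}. Thus $\omega,\dots,\nabla_\Theta^d\omega$ is a frame of $\MM$ over $U$. No $\omega_k$ vanishes identically, by \eqref{eq:yukawa}. So the Hodge numbers of $\MM$ are all $1$, the first $k+1$ members of the frame span $F^{d-k}\MM$, and the $\omega_k$ vanish nowhere. As $\MM$ is irreducible and contains the classes of type $(d,0)$ and $(0,d)$, it is real. We take for $\VV$ its orthogonal complement.

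(2) Periods identify the flat sections of $\MM$ with $\CC[\varepsilon]/(\varepsilon^{d+1})$, and $\omega$ with $z^\varepsilon F_0$. The logarithm of the monodromy is a multiple of $\varepsilon$, so $W_{2(d-k)}=(\varepsilon^k)$. The section $I_k^{-1}\nabla_\Theta\cdots I_1^{-1}\nabla_\Theta(I_0^{-1}\omega)$ of $F^{d-k}$ lifts $\widetilde\omega_k$. It corresponds to $\varepsilon^kz^\varepsilon F_k/I_k=\varepsilon^k+O(\varepsilon^{k+1})$. So it lies in $W_{2(d-k)}$ and has constant class in the graded piece.

(3) The exponents of \eqref{eq:PF} at $x=0$ are $0,1,\dots,d-1$ and $(d-1)/2$. In increasing order they are the numbers $k+\nu_k$. The product $\|\omega_0\|\cdots\|\omega_k\|$ is the Hodge norm of $\omega\wedge\dots\wedge\nabla_\Theta^k\omega$. By Schmid's norm estimates \cite{Sch}, up to powers of $|\log|x||$ this is the size of its largest coordinate in a flat frame. In a Frobenius basis, the coordinates are the Wronskians of $k+1$ solutions. The largest belongs to the $k+1$ smallest exponents, and has order $\nu_0+\dots+\nu_k$.
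\end{proof}

\subsection{Proof of the Main Theorem}
The theorem of Zinger and Popa, in the form given in \cite[Thm.~1.3]{KL}, states that
\begin{equation}\label{eq:A}
\begin{split}
F_1^A(q)={}&-\frac1{24}\Bigl(\int_Xc_{d-1}(X)H\Bigr)\log z+\frac{\chi(X)}{24}\log I_0\\
&-\frac{(d+1)(3d-2)}{48}\log(1-\mu z)-\frac12\sum_{p=0}^{d-1}\binom{d+1-p}2\log I_p .
\end{split}
\end{equation}

Let $\zeta$ be the frame of $\lambda_\bcov$ formed from the $\omega_k$ and from flat generators of $\det\VV$ and of the $\det R^{2p}f_*\CC$, $2p\neq d$. These flat generators have constant $L^2$ norm. They can be chosen real, so their monodromy is $\pm1$, and their squares are algebraic by regularity of the Gauss--Manin connection. Hence $\GRR(\zeta^{12\kappa})=u\,\omega^{\chi\kappa}$ for a unit $u=c\,z^\alpha(1-\mu z)^\beta$ on $U_\CC$. Up to a constant factor,
\[
\tau_\bcov(Z_z)=|u|^{1/(6\kappa)}\,\|\omega\|^{\chi/6}\prod_{k=0}^d\|\omega_k\|^{2(-1)^{d+1}(d-k)} .
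\]
By \cite[Thm.~B]{EFM21} and Lemma \ref{lem:family}, $\log\tau_\bcov=\gamma_d\log|x|^2+o(\log|x|)$ as $x\to0$, where $\gamma_d=(d+1)/24$ for $d$ odd and $\gamma_d=(2-d)/24$ for $d$ even. By Lemma \ref{lem:hodge}(3), $\nu_0=0$ and $\sum(d-k)\nu_k=-\frac12\lfloor d^2/4\rfloor$. Therefore
\[
\frac\beta{12\kappa}=\gamma_d-\frac{(-1)^d}2\Bigl\lfloor\frac{d^2}4\Bigr\rfloor=(-1)^{d+1}\frac{(d+1)(3d-2)}{24}.
\]
By Lemma \ref{lem:hodge}(2), replacing $\omega_k$ by $\widetilde\omega_k$ turns $\zeta$ into a constant multiple of $\eta_\bcov$. So, for some constant $c'$,
\[
g(z)=c'\,z^\alpha(1-\mu z)^\beta\,I_0^{\chi\kappa}\prod_{p=0}^{d-1}I_p^{12\kappa(-1)^{d+1}\binom{d+1-p}2}.
\]
Theorem A gives $c'=\pm1$ and $\alpha=(-1)^{d+1}\kappa\int_Xc_{d-1}(X)H$. Since $\chi=(-1)^d\chi(X)$, comparison with \eqref{eq:A} proves part (1). Part (2) then follows from \eqref{eq:taug}.\qed

\subsection{An explicit form}
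Let $b_k$ be the Betti numbers of $Z_z$, and put $c=\frac12\sum_k(-1)^{k+1}k^2b_k$.

\begin{corollary}\label{cor:explicit}
Near $z=0$,
\[
\tau_\bcov(Z_z)=(2\pi)^c(\deg X)^{(-1)^d\lfloor d^2/4\rfloor}
\Bigl|\exp\bigl((-1)^dF_1^A\bigr)\Bigr|^4\,\|\widetilde\omega_0\|_{L^2}^{\chi/6}\prod_{k=0}^d\|\widetilde\omega_k\|_{L^2}^{2(-1)^{d+1}(d-k)} .
\]
\end{corollary}

\begin{proof}
For $2p\neq d$ we have $\|\eta_{p,p}\|^2=(2\pi)^{2pb_{2p}}\mathrm{vol}_{2p}$. As the intersection form is unimodular, $\mathrm{vol}_d=(2\pi)^{-db_d}$. So \eqref{eq:metrics} gives
\[
\|\eta_\bcov\|^2_{L^2,\bcov}=(2\pi)^{-c}\prod_{k=0}^d\|\eta_{d-k,k}\|^{2(-1)^d(d-k)}.
\]
For $k>d/2$ we saw that $\eta_{d-k,k}=\pm\widetilde\omega_k/\deg X$. For $k<d/2$, duality and \eqref{eq:yukawa} give $\eta_{d-k,k}=\pm\widetilde\omega_k$. For $k=d/2$, write $\eta_{k,k}=\widetilde\omega_k\wedge v$ with $v$ a flat section of $\det\VV$. The lattice $H^{k,k}$ is unimodular, so $|\langle v,v\rangle|=1/\deg X$ by \eqref{eq:yukawa}. Since $\VV$ is real and stable under the Hodge star, $\|v\|^2=|\langle v,v\rangle|$. The total exponent of $\deg X$ is therefore $2(-1)^{d+1}\sum(d-k)\nu_k=(-1)^d\lfloor d^2/4\rfloor$.
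\end{proof}

\begin{remark}\label{rmk:dwork}
Let $r=1$ and $z=((n+1)\psi)^{-(n+1)}$. The substitution $y_j=x_j^{n+1}/((n+1)\psi x_0\cdots x_n)$ identifies $Z_z$ birationally with the quotient of the Dwork hypersurface used in \cite{EFM22}. It has degree $(n+1)^d$ on tori. So $\widetilde\omega_k=\pm(n+1)^d\,\widetilde\eta_k$, for the sections $\widetilde\eta_k$ of \cite[Def.~5.7]{EFM22}. The constant of \cite[Thm.~5.9]{EFM22} is thus
\[
(2\pi)^c\,(n+1)^{d\chi/6+(-1)^d(\lfloor d^2/4\rfloor-d^2(d+1))}.
\]
\end{remark}

\section{An exact Chowla--Selberg formula}

In this last section $X$ is a hypersurface of degree $\nu=n+1=d+2$. The mirror family of \cite[\S3]{EFM22} is smooth at $\psi=0$, where its fiber $Z_{\mathrm{Fer}}$ is a crepant resolution of a quotient of the Fermat hypersurface. We evaluate its BCOV invariant by continuing Corollary \ref{cor:explicit} to that point. Put $\gamma(x)=\Gamma(x)/\Gamma(1-x)$.

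\begin{theorem}\label{thm:CS}
For every $n\geq4$,
\[
\tau_\bcov(Z_{\mathrm{Fer}})=(2\pi)^c\,\nu^e\,\gamma\Bigl(\frac1\nu\Bigr)^{\nu\chi/12}\prod_{k=0}^d\gamma\Bigl(\frac{k+1}\nu\Bigr)^{(-1)^{d+1}\nu(d-k)},
\]
where
\[
e=-\frac\chi{12}+(-1)^d\Bigl(\Bigl\lfloor\frac{d^2}4\Bigr\rfloor+\frac{\nu^2(\nu-1)}{12}-\frac{d(d+1)}2\Bigr).
\]
\end{theorem}

\begin{proof}
Insert \eqref{eq:A} in Corollary \ref{cor:explicit}. The $I_p$ cancel, and by real analyticity we obtain on all of $U$
\begin{equation}\label{eq:global}
\tau_\bcov=(2\pi)^c\nu^{(-1)^d\lfloor d^2/4\rfloor}|z|^{a/6}|1-\mu z|^{\beta/(6\kappa)}\|\omega\|^{\chi/6}\prod_{k=0}^d\|\omega_k\|^{2(-1)^{d+1}(d-k)} .
\end{equation}
The relation $c(X)(1+\nu H)=(1+H)^\nu$ gives $a=\chi/\nu-(-1)^d\binom\nu2$. By Remark \ref{rmk:dwork} and \cite{FZ}, the value we want is the limit of \eqref{eq:global} as $\psi\to0$, where $z=(\nu\psi)^{-\nu}$ and $\mu z=\psi^{-\nu}$.

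The exponents of \eqref{eq:PF} at $\psi=0$ are $1,\dots,d+1$. So $\omega=\sum_{m\geq1}\psi^m\alpha_m$ with flat sections $\alpha_m$, and $\alpha_1,\dots,\alpha_{k+1}$ span $F^{d-k}\MM$ at $\psi=0$. The monodromy around $z=\infty$ is real and preserves the Hodge structure at $\psi=0$. It has the eigenvectors $\alpha_1,\dots,\alpha_{d+1}$, whose eigenvalues are the successive powers of a primitive $\nu$-th root of unity. Hence $\alpha_{k+1}$ has type $(d-k,k)$. Put $\phi_k=\nu^{-k}k!\,\alpha_{k+1}$. Then $\omega_k\sim\pm\psi^{k+1}\phi_k$, and $\bar\phi_k$ is a multiple of $\phi_{d-k}$.

The function $\langle\omega_k,\omega_{d-k}\rangle$ is a unit on $U$, of modulus $\|\omega_k\|\|\omega_{d-k}\|$. By \eqref{eq:yukawa} and Lemma \ref{lem:hodge}(3), it equals $\pm\nu/(1-\mu z)$. Hence $\|\phi_k\|\|\phi_{d-k}\|=\nu$.

The ratio $\|\phi_k\|/\|\phi_{d-k}\|$ is the modulus of the ratio of their periods over any real cycle on which they do not vanish. We use the cycle that gives $I_0$. Up to sign, $I_0$ is the Mellin--Barnes integral
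\[
\frac1{2\pi i}\int\frac{\Gamma(-s)\Gamma(\nu s+1)}{\Gamma(s+1)^{\nu-1}}e^{\pi is}(\nu\psi)^{-\nu s}\,ds .
\]
Its residue at $s=-m/\nu$ shows that the coefficient of $\psi^m$ in the continuation of $I_0$ has modulus
\[
\frac{\nu^{m-1}\,\Gamma(m/\nu)}{(m-1)!\,\Gamma(1-m/\nu)^{\nu-1}}\qquad(1\leq m<\nu).
\]
The ratio is therefore $\gamma((k+1)/\nu)^\nu$, and $\|\phi_k\|^2=\nu\,\gamma((k+1)/\nu)^\nu$. We substitute this in \eqref{eq:global}. The powers of $|\psi|$ cancel, as they must since the limit is finite and non-zero, and the stated formula remains.
\end{proof}

\begin{remark}
The normalizations can be tested in low dimension. For $n=2$ the right hand side is $3\,\Gamma(1/3)^6/(2\pi)^4$. This equals $2\operatorname{Im}(\rho)|\eta(\rho)|^4$ at $\rho=e^{2\pi i/3}$, with $\eta$ the Dedekind function, which is the value given by Kronecker's limit formula. For $n=3$ it is $(2\pi)^{-52}$, which is the value obtained from the definition for a Ricci-flat $K3$ surface.
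\end{remark}

\begin{thebibliography}{KKMS}

\bibitem[AE]{AE} G.~Ab\'anades-Joglar and D.~Eriksson, \emph{Genus one mirror symmetry and surfaces with trivial first Chern class}, arXiv:2611.34594.

\bibitem[ARS]{ARS} C.~Arnal, A.~Renaudineau and K.~Shaw, \emph{Lefschetz section theorems for tropical hypersurfaces}, Ann. H. Lebesgue 4 (2021).

\bibitem[Bat93]{Bat93} V.~Batyrev, \emph{Variations of the mixed Hodge structure of affine hypersurfaces in algebraic tori}, Duke Math. J. 69 (1993).

\bibitem[Bat94]{Bat94} V.~Batyrev, \emph{Dual polyhedra and mirror symmetry for Calabi--Yau hypersurfaces in toric varieties}, J. Algebraic Geom. 3 (1994).

\bibitem[BB]{BB} V.~Batyrev and L.~Borisov, \emph{On Calabi--Yau complete intersections in toric varieties}, in Higher-dimensional complex varieties (Trento, 1994), de Gruyter, 1996.

\bibitem[BK]{BK} V.~Batyrev and M.~Kreuzer, \emph{Integral cohomology and mirror symmetry for Calabi--Yau 3-folds}, in Mirror symmetry V, AMS/IP Stud. Adv. Math. 38, 2006.

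\bibitem[BvS]{BvS} V.~Batyrev and D.~van Straten, \emph{Generalized hypergeometric functions and rational curves on Calabi--Yau complete intersections in toric varieties}, Comm. Math. Phys. 168 (1995).

\bibitem[BCOV]{BCOV} M.~Bershadsky, S.~Cecotti, H.~Ooguri and C.~Vafa, \emph{Kodaira--Spencer theory of gravity and exact results for quantum string amplitudes}, Comm. Math. Phys. 165 (1994).

\bibitem[BH]{BH} F.~Beukers and G.~Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989).

\bibitem[CLS]{CLS} D.~Cox, J.~Little and H.~Schenck, \emph{Toric varieties}, Grad. Stud. Math. 124, AMS, 2011.

\bibitem[DHZ]{DHZ} D.~Dais, C.~Haase and G.~Ziegler, \emph{All toric local complete intersection singularities admit projective crepant resolutions}, Tohoku Math. J. 53 (2001).

\bibitem[Del]{Del} P.~Deligne, \emph{Local behavior of Hodge structures at infinity}, in Mirror symmetry II, AMS/IP Stud. Adv. Math. 1, 1997.

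\bibitem[EFM21]{EFM21} D.~Eriksson, G.~Freixas i Montplet and C.~Mourougane, \emph{BCOV invariants of Calabi--Yau manifolds and degenerations of Hodge structures}, Duke Math. J. 170 (2021).

\bibitem[EFM22]{EFM22} D.~Eriksson, G.~Freixas i Montplet and C.~Mourougane, \emph{On genus one mirror symmetry in higher dimensions and the BCOV conjectures}, Forum Math. Pi 10 (2022), e19.

\bibitem[EP]{EP} D.~Eriksson and M.~Pochekai, \emph{Genus one mirror symmetry for intersection of two cubics in $\PP^5$}, arXiv:2410.08897.

\bibitem[FLY]{FLY} H.~Fang, Z.~Lu and K.-I.~Yoshikawa, \emph{Analytic torsion for Calabi--Yau threefolds}, J. Differential Geom. 80 (2008).

\bibitem[FZ]{FZ} L.~Fu and Y.~Zhang, \emph{Motivic integration and birational invariance of BCOV invariants}, Selecta Math. 29 (2023).

\bibitem[GS]{GS} H.~Gillet and C.~Soul\'e, \emph{An arithmetic Riemann--Roch theorem}, Invent. Math. 110 (1992).

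\bibitem[GrS]{GrS} M.~Gross and B.~Siebert, \emph{Mirror symmetry via logarithmic degeneration data, II}, J. Algebraic Geom. 19 (2010).

\bibitem[IKMZ]{IKMZ} I.~Itenberg, L.~Katzarkov, G.~Mikhalkin and I.~Zharkov, \emph{Tropical homology}, Math. Ann. 374 (2019).

\bibitem[KKMS]{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

\bibitem[KL]{KL} B.~Kim and H.~Lho, \emph{Mirror theorem for elliptic quasimap invariants}, Geom. Topol. 22 (2018).

\bibitem[MR]{MR} D.~Matessi and A.~Renaudineau, \emph{Mirror symmetry for tropical hypersurfaces and patchworking}, arXiv:2407.13611.

\bibitem[Pop]{Pop} A.~Popa, \emph{The genus one Gromov--Witten invariants of Calabi--Yau complete intersections}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem[Sai]{Sai} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990).

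\bibitem[Sch]{Sch} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem[Ste]{Ste} J.~Steenbrink, \emph{Limits of Hodge structures}, Invent. Math. 31 (1976).

\bibitem[SV]{SV} A.~Stewart and V.~Vologodsky, \emph{Motivic integral of K3 surfaces over a non-archimedean field}, Adv. Math. 228 (2011).

\bibitem[Zin]{Zin} A.~Zinger, \emph{Standard versus reduced genus-one Gromov--Witten invariants}, Geom. Topol. 12 (2008); \emph{The reduced genus 1 Gromov--Witten invariants of Calabi--Yau hypersurfaces}, J. Amer. Math. Soc. 22 (2009).

\end{thebibliography}
\end{document}
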